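\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\FillRad}{FillRad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The shortest periodic geodesic on a 2-sphere]{Optimal constants in curvature-free bounds for the shortest periodic geodesic on a 2-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(M)$ be the length of a shortest non-trivial periodic geodesic on a Riemannian $2$-sphere $M$. We find the best possible upper bounds for $L(M)$ in terms of the filling radius, the radius and the Urysohn width of $M$. The optimal constants are $12$, $4$ and $4$. All three are approached by one explicit family of smooth metrics built from three Busemann functions on the hyperbolic plane.

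For the same metrics $L(M)\geq({8\over 3}-o(1))\diam(M)$. The previously known examples with $L(M)>2\diam(M)$ were small perturbations of the round sphere, due to F.~Balacheff, C.~Croke and M.~Katz.
\end{abstract}

\maketitle

\section{Main results}

Let $M$ be a closed Riemannian manifold, and let $L(M)$ denote the smallest length of a non-trivial periodic geodesic on $M$. M.~Gromov asked whether $L(M)$ is at most a dimensional constant times the diameter of $M$ (see \cite{G}). If $M$ is not simply connected, then $L(M)\leq 2\diam(M)$. If $M$ is essential (for example, if it is a surface other than the sphere), then $L(M)\leq 6\FillRad(M)$, where $\FillRad$ is the filling radius (\cite{G}). The round projective plane shows that the constants $2$ and $6$ cannot be lowered (\cite{K}). This paper is about the corresponding constants for the $2$-sphere.

For Riemannian $2$-spheres C.~Croke \cite{C} proved that $L(M)\leq 9\diam(M)$. The constant was reduced to $5$ by M.~Maeda \cite{M}, and to $4$ by A.~Nabutovsky and R.~Rotman \cite{NR} and by S.~Sabourau \cite{S}. Sabourau obtained the stronger inequality
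\begin{equation}\label{sab}
L(M)\leq 12\FillRad(M),
\end{equation}
which gives the diameter bound because $\FillRad(M)\leq{1\over 3}\diam(M)$ (\cite{K}). For metrics of non-negative curvature I.~Adelstein and F.~Vargas Pallete \cite{AV} replaced $4$ by $3$.

Much less is known about lower bounds for these constants. It was conjectured in \cite{NR} that $L(M)\leq 2\diam(M)$, as for the round sphere. F.~Balacheff, C.~Croke and M.~Katz \cite{BCK} disproved this by finding Zoll metrics near the round one for which the ratio $L/\diam$ exceeds $2$ by an unspecified small amount. We show that the ratio can be considerably larger.

\medskip
\noindent{\bf Main Theorem A.} {\it For every $\epsilon>0$ there is a smooth Riemannian $2$-sphere $M$ such that}
$$L(M)>\Big({8\over 3}-\epsilon\Big)\diam(M).$$
\medskip

We do not know whether $8/3$ is the optimal constant for the diameter. For three related measures of size we have a complete answer.

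\begin{definition}
The {\it radius} of $M$ is $\rad(M)=\min_x\max_y\dist(x,y)$. The {\it Urysohn width} $\wid(M)$ is the infimum of the numbers $u$ such that $M$ has a continuous map to a finite graph with all fibers of diameter $<u$. The {\it filling radius} $\FillRad(M)$ is the infimum of the numbers $\rho$ such that the fundamental class of $M$ vanishes in the $\rho$-neighborhood of $M$ in $L^\infty(M)$. Here $M$ is embedded by $x\mapsto\dist(x,\cdot)$.
\end{definition}

\noindent{\bf Main Theorem B.} {\it As $M$ runs over all smooth Riemannian $2$-spheres,}
$$\sup_M{L(M)\over\FillRad(M)}=12,\qquad \sup_M{L(M)\over\rad(M)}=4,\qquad \sup_M{L(M)\over\wid(M)}=4.$$
\medskip

Thus Sabourau's inequality is sharp, and the constant for the sphere is exactly twice Gromov's constant for essential manifolds. The upper bound $4\rad(M)$ is implicit in \cite{NR} and \cite{S}. The upper bound $4\wid(M)$ is obtained by the same method. It improves the bound $6\wid(M)$ that follows from (\ref{sab}) and the inequality $\FillRad\leq{1\over 2}\wid$ of \cite{G}. The main content of Theorem B is the optimality of the three constants. This, as well as Theorem A, follows from the next theorem on letting $R\to\infty$.

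\begin{theorem}\label{example}
For every $R\geq 10$ there is a smooth Riemannian $2$-sphere $M_R$ with the following properties.

A. $L(M_R)\geq 4R-14$. The same lower bound holds for the lengths of all non-trivial geodesic loops based at a certain point $p\in M_R$.

B. $\diam(M_R)\leq{3\over 2}R+3$, $\ \rad(M_R)\leq R+2\ $ and $\ \wid(M_R)\leq R+3$.

C. $\FillRad(M_R)\leq{1\over 3}(R+2)$.
\end{theorem}

{\bf Remark.} Every point of a Riemannian $2$-sphere is the base point of a non-trivial geodesic loop of length $\leq 4\diam(M)$ (\cite{R}), and $4$ cannot be replaced by $2$ (\cite{BCK}). By Theorem \ref{example} it cannot be replaced by any number less than $8/3$.

\medskip
{\bf Question.} Is $L(M)\leq{8\over 3}\diam(M)$ for every Riemannian $2$-sphere?
\medskip

Let us describe the construction and the contents of the following sections. Let $F$ be the sum of the Busemann functions of the three vertices of an ideal hyperbolic triangle. The convex domain $\Omega=\{F\leq 3R\}$ is a neighborhood of a tripod with legs of length about $3R$. At distance $z$ from the center of the tripod it extends to distance about $R-z/3$ on either side of the leg. The three tips divide $\partial\Omega$ into three sides. Roughly speaking, $M_R$ is obtained by collapsing $\partial\Omega$ to a point $p$. Two points of $M_R$ can be joined through the center of the tripod or through $p$, and one of these routes has length at most about ${3\over 2}R$.

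The difficulty is to control {\it all} periodic geodesics. They behave like billiard trajectories in $\Omega$ that are either periodic or orthogonal to $\partial\Omega$ at both ends. (Such trajectories were studied by K.~Irie in \cite{I}.) Our key observation is that the translation of the hyperbolic plane along a leg of the tripod increases $F$ on both sides of $\partial\Omega$ adjacent to that leg, except very close to the two other tips. The momentum associated with this translation therefore changes monotonically for as long as a trajectory stays away from the third side. Hence every periodic geodesic must visit all three sides, and this takes length $4R-O(1)$.

Section 2 contains the necessary computations in the hyperbolic plane. In Section 3 we define the metrics and prove Theorem \ref{example} A. Following V.~Benci and F.~Giannoni \cite{BG}, we replace the billiard wall by a steep potential. Parts B and C are proved in Section 4. In Section 5 we prove the upper bounds needed for Theorem B.

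\section{The sum of three Busemann functions}

Let $h=4|dw|^2/(1-|w|^2)^2$ be the hyperbolic metric on the unit disc, and let $o$ be the center of the disc. In this section all lengths, gradients and Hessians refer to $h$. For $j=0,1,2$ let $\xi_j=e^{2\pi ij/3}$, and put
$$b_j(w)=\ln{|\xi_j-w|^2\over 1-|w|^2},\qquad F(w)=b_0+b_1+b_2=\ln{|1-w^3|^2\over(1-|w|^2)^3}.$$
The function $b_j$ is the Busemann function of $\xi_j$. It satisfies $|\nabla b_j|=1$ and $\Hess b_j=h-db_j\otimes db_j$. If a unit speed geodesic $x(s)$ starts at an angle $\alpha$ to the direction of $\xi_j$, then
\begin{equation}\label{busemann}
b_j(x(s))-b_j(x(0))=\ln(\cosh s-\cos\alpha\,\sinh s).
\end{equation}
At any point the three vectors $\nabla b_j$ are distinct, so they are not all parallel. Therefore
\begin{equation}\label{hess}
0<\Hess F\leq 3h,\qquad |\nabla F|\leq 3.
\end{equation}
By symmetry $F$ attains its minimum $0$ at $o$.

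Let $Y$ be the tripod formed by the three geodesic rays from $o$ to the points $\xi_j$; we call them {\it legs}. From each point of a leg draw the two geodesic rays that make the angle $\pi/3$ with the outward direction of the leg. We call these rays {\it ribs}. There are three ribs at $o$, and they end at the points $-\xi_j$. The ribs attached to the leg $o\xi_j$ are the translates along this leg of two ribs at $o$, and they fill the sector $|\arg(w/\xi_j)|\leq\pi/3$ without overlaps. Thus every point $x\notin Y$ lies on exactly one rib. Denote the initial point of this rib by $\Pi(x)$, and let $\Pi(x)=x$ for $x\in Y$. The map $\Pi$ is continuous. Put
$$z(x)=\dist(o,\Pi(x)),\qquad s(x)=\dist(\Pi(x),x).$$

\begin{lemma}\label{ribs}
The function $F$ is strictly increasing along each leg and each rib, and
$$F\geq z+3s-5.$$
Also, $|\nabla F|\geq{1\over 2}$ wherever $F\geq 5$.
\end{lemma}

\begin{proof}
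Monotonicity along the legs follows from (\ref{hess}). Let $y=\tanh(z/2)$ be a point of the leg $o\xi_0$. Then
$$F(y)=z+2\ln{1+y+y^2\over(1+y)^2}\geq z+2\ln{3\over 4}.$$
The directions from $y$ to $\xi_1$ and $\xi_2$ make the same angle $\alpha\in[2\pi/3,\pi)$ with the direction to $\xi_0$. So the initial derivative of $F$ along a rib at $y$ is
$$-\cos{\pi\over 3}-\cos\Big(\alpha-{\pi\over 3}\Big)-\cos\Big(\alpha+{\pi\over 3}\Big)=-{1\over 2}-\cos\alpha\geq 0,$$
and $F$ is strictly increasing along the rib by (\ref{hess}). The rib makes an angle $\geq\pi/3$ with each of the three directions. By (\ref{busemann}) each $b_j$ increases by at least $s-\ln 4$ along its initial segment of length $s$. Since $3\ln 4+2\ln{4\over 3}<5$, we get $F\geq z+3s-5$.

In particular, $\dist(o,x)\leq F(x)+5$. Convexity of $F$ along the segment $ox$ now gives $|\nabla F(x)|\geq F(x)/(F(x)+5)$.
\end{proof}

Let $X_j$ be the Killing field that generates the unit speed translation along the leg $o\xi_j$ towards $\xi_j$. Let
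$$N_j=\Big\{w:\ 0<|w|<1,\ \ |\arg(-w/\xi_j)|<{\pi\over 3}+1-|w|\Big\}.$$
Near the unit circle this open set is only slightly larger than the sector of angle $2\pi/3$ opposite to $\xi_j$.

\begin{lemma}\label{killing}
{\bf (Monotonicity)} If $w\neq o$ and $w\notin N_j$, then $X_jF(w)>0$.
\end{lemma}

\begin{proof}
By symmetry we may take $j=0$. The flow of $X_0$ is $\dot w=(1-w^2)/2$. Along this flow
$${d\over dt}\ln(1-|w|^2)=-\re w,\qquad {d\over dt}\ln|1-w^3|^2=-3\re{w^2(1+w)\over 1+w+w^2}.$$
Hence for $w=re^{i\theta}$
$$X_0F=3\re{w\over 1+w+w^2}={3r\big((1+r^2)\cos\theta+r\big)\over|1+w+w^2|^2}.$$
Put $\beta=1-r$. If $w\notin N_0$, then $|\theta|\leq 2\pi/3-\beta$, and so
$$\cos\theta\geq-{1\over 2}\cos\beta+{\sqrt 3\over 2}\sin\beta\geq-{1\over 2}+{\beta\over 2}.$$
It follows that $(1+r^2)\cos\theta+r\geq{1\over 2}\beta(1+r^2-\beta)>0$.
\end{proof}

From now on $R\geq 10$ is fixed, and $Z$ denotes the compact annulus $\{3R-1\leq F\leq 3R\}$.

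\begin{lemma}\label{three}
{\bf (Three Sides)} A path that meets each of the three sets $N_j\cap Z$ has length at least $4R-9$.
\end{lemma}

\begin{proof}
Choose points $w_j\in N_j\cap Z$ on the path. Put
$$r_j=|w_j|,\qquad m_j=|1-w_j^3|\leq 2,\qquad q_{ij}=|1-\bar w_iw_j|,$$
and let $\alpha_{ij}\in[0,\pi]$ be the angle between $w_i$ and $w_j$ at $o$. The inequality $F(w_j)\geq 3R-1$ means that
\begin{equation}\label{deep}
1-r_j^2\leq m_j^{2/3}e^{1/3-R}.
\end{equation}
In particular, $1-r_j<0.01$. From $q_{ij}^2=(1-r_ir_j)^2+4r_ir_j\sin^2(\alpha_{ij}/2)$ we see that
\begin{equation}\label{q}
q_{ij}\geq\max\{1-r_i,\ 1-r_j,\ \alpha_{ij}/2\}.
\end{equation}
The points $\xi_0,\xi_1,\xi_2$ divide the unit circle into three closed arcs. Let $S_j$ be the arc opposite to $\xi_j$. Then $w_j/r_j$ is within angular distance $1-r_j$ of $S_j$. This has two consequences.

First, let $i\neq j$. Any path on the circle from $S_i$ to $S_j$ contains one of the points $\xi_l$. So for some $l$ the angle between $w_i$ and $\xi_l$ is at most $\alpha_{ij}+(1-r_i)+(1-r_j)\leq 4q_{ij}$. Then $|w_i-\xi_l|\leq 5q_{ij}$, and
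\begin{equation}\label{near}
m_i=|\xi_l^3-w_i^3|\leq 15q_{ij}.
\end{equation}

Second, for each $j$ there is $k\neq j$ with $q_{jk}\geq 1/2$. Indeed, choose $k$ so that the angle between $w_j$ and $\xi_k$ is at most $\pi/3$. Then the angular distance from $w_j/r_j$ to $S_k$ is at least $\pi/3$. Hence $k\neq j$ and $\alpha_{jk}\geq\pi/3-0.01>1$, and we apply (\ref{q}).

Now let $w_j$ be the point that the path visits between the other two. Choose $k$ as above, and let $i$ be the remaining index. By (\ref{near}), applied to both $m_i$ and $m_j$,
$$q_{ij}\geq{1\over 15}m_i^{1/3}m_j^{2/3},\qquad q_{jk}\geq{1\over 2}\geq{1\over 3}m_k^{1/3}.$$
The distance $d_{ij}$ between $w_i$ and $w_j$ satisfies
$$e^{d_{ij}}\geq\cosh^2{d_{ij}\over 2}={q_{ij}^2\over(1-r_i^2)(1-r_j^2)}.$$
Together with (\ref{deep}) this gives
$$e^{d_{ij}+d_{jk}}\geq{q_{ij}^2\,q_{jk}^2\over m_i^{2/3}m_j^{4/3}m_k^{2/3}}\,e^{4R-4/3}\geq{e^{4R-4/3}\over 45^2}>e^{4R-9}.$$
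The length of the path is at least $d_{ij}+d_{jk}$.
\end{proof}

\section{Construction of the spheres. (Proof of Theorem \ref{example} A.)}

Let $\eta=1/(24R)$. Let $v(u)=e^{1-1/u}$ for $u>0$ and $v(u)=0$ for $u\leq 0$. On $\Omega=\{F\leq 3R\}$ define a smooth potential
$$V=\psi(F),\qquad\text{where}\quad\psi(t)=v\Big(1+{t-3R\over\eta}\Big).$$
Then $V=0$ outside $Z$, $V<1$ in the interior of $\Omega$, and $V=1$ on $\partial\Omega$. As $v'\geq v$ on $(-\infty,1]$, we have
\begin{equation}\label{steep}
\psi'(F)\geq 24R\,V\geq 0.
\end{equation}
Consider the metric
$$g=(1-V)h$$
on the interior of $\Omega$. By the Maupertuis principle its geodesics are, up to reparametrization, the solutions of
\begin{equation}\label{newton}
\nabla_t\dot x=-{1\over 2}\nabla V,\qquad|\dot x|^2+V=1,
\end{equation}
where $\nabla$ and $|\cdot|$ still refer to $h$. The $g$-length of a solution is $\int(1-V)\,dt$.

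We will use two properties of the solutions. Since $X_j$ is a Killing field of $h$,
\begin{equation}\label{momentum}
{d\over dt}\,h(X_j,\dot x)=-{1\over 2}\psi'(F)\,X_jF.
\end{equation}
Next, $|\nabla F|\geq 1/2$ on $Z$ by Lemma \ref{ribs}. So (\ref{hess}) and (\ref{steep}) give
\begin{equation}\label{virial}
{d^2\over dt^2}F(x(t))=\Hess F(\dot x,\dot x)-{1\over 2}\psi'(F)|\nabla F|^2\leq 3(1-V)-3RV.
\end{equation}
The right hand side is negative if $V\geq 1/2$.

The metric $g$ degenerates on $\partial\Omega$, so we cut off a thin collar and attach a cap instead. For $\delta\in(0,{1\over 2})$ let $\Omega_\delta=\{V\leq 1-\delta^2\}$. This is a sublevel set of $F$, hence a closed disc with smooth boundary. In Fermi coordinates near $\partial\Omega_\delta$ we can write
$$g=d\rho^2+\phi_0(\rho,\theta)^2d\theta^2,\qquad\theta\in\mathbb R/2\pi\mathbb Z,$$
where $\rho=1/3$ on $\partial\Omega_\delta$ and $\rho$ increases into $\Omega_\delta$. Geodesics satisfy $\rho''=\phi_0\,\partial_\rho\phi_0\,(\theta')^2$. By (\ref{virial}), $F$ has a non-degenerate local maximum along any geodesic tangent to $\partial\Omega_\delta$. Therefore $\partial_\rho\phi_0>0$ near $\rho=1/3$.

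Choose a smooth function $\phi(\rho,\theta)$, $0\leq\rho\leq 1/3$, such that
$$\partial_\rho\phi>0,\qquad\phi=\rho\ \text{ near }\rho=0,\qquad\phi=\phi_0\ \text{ near }\rho=1/3.$$
For instance, take $\partial_\rho\phi=\chi_0+\chi_1\partial_\rho\phi_0+c(\theta)(1-\chi_0-\chi_1)$, where $\chi_0(\rho)$ and $\chi_1(\rho)$ are cut-off functions equal to $1$ near $0$ and near $1/3$, respectively. The function $c(\theta)$ is determined by the condition $\phi(1/3,\theta)=\phi_0(1/3,\theta)$, and it is positive if the supports of $\chi_0,\chi_1$ are short enough. The {\it cap} is the disc $\{\rho\leq 1/3\}$ with the metric $d\rho^2+\phi^2d\theta^2$. Denote its center by $p$.

Attaching the cap to $(\Omega_\delta,g)$ we obtain a smooth Riemannian $2$-sphere. We define $M_R$ to be this sphere, with $\delta$ small enough for the following lemma.

\begin{lemma}\label{visit}
If $\delta$ is sufficiently small, then a solution $x:[0,T]\to\Omega_\delta$ of (\ref{newton}) meets all three sets $N_j\cap Z$ in each of the following cases:

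(1) $x$ is periodic with period $T$;

(2) $x$ has both endpoints on $\partial\Omega_\delta$ and meets the set $\{V<1/2\}$.
\end{lemma}

\begin{proof}
Suppose that $x$ misses $N_j\cap Z$. By Lemma \ref{killing} and compactness, $X_jF\geq\mu$ on $Z\setminus N_j$ for some $\mu>0$ that does not depend on $\delta$. Since $\psi'(F)$ vanishes outside $Z$, (\ref{steep}) and (\ref{momentum}) imply that
\begin{equation}\label{drop}
h(X_j,\dot x(0))-h(X_j,\dot x(T))\geq 12R\mu\int_0^TV\,dt.
\end{equation}

In case (1) the left hand side is zero. Then $V=0$ along $x$, and $x$ is a periodic geodesic in the hyperbolic plane. This is impossible.

In case (2), $|\dot x(0)|=|\dot x(T)|=\delta$, so the left hand side is at most $2\delta\max_Z|X_j|$. Let $d_0>0$ be the hyperbolic distance between the curves $\{V=1/2\}$ and $\{V=3/4\}$. The solution crosses the annulus between them with speed at most $1$, so $\int V\,dt\geq d_0/2$. This contradicts (\ref{drop}) if $\delta<3R\mu d_0/\max_Z|X_j|$.
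\end{proof}

\begin{proof}[Proof of Theorem \ref{example} A]
Let $\gamma$ be a non-trivial periodic geodesic on $M_R$, or a non-trivial geodesic loop based at $p$. It cannot lie in the cap. Indeed, at a point of $\gamma$ where $\rho$ is maximal we would have $\rho''=\phi\,\partial_\rho\phi\,(\theta')^2>0$. So $\gamma$ meets the interior of $\Omega_\delta$. Take a point where $F$ attains its minimum on $\gamma\cap\Omega_\delta$. By (\ref{virial}), $V<1/2$ at this point.

Follow $\gamma$ from this point in both directions until it reaches $\partial\Omega_\delta$. If it never does, take one full period of $\gamma$. We obtain a solution $x:[0,T]\to\Omega_\delta$ to which Lemma \ref{visit} applies. Its $g$-length $\ell=\int_0^T(1-V)\,dt$ is at most the length of $\gamma$. As $|\dot x|\leq 1$, Lemmas \ref{visit} and \ref{three} show that
$$T\geq 4R-9.$$

It remains to compare $T$ with $\ell$. The values of ${d\over dt}F(x(t))$ at $t=0$ and $t=T$ are equal in case (1). In case (2) both have absolute value at most $3\delta$. Integrating (\ref{virial}) we get
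$$-3\leq-6\delta\leq 3\ell-3R\int_0^TV\,dt.$$
Hence
$$T=\ell+\int_0^TV\,dt\leq\ell+{\ell+1\over R}.$$
If $\ell\leq 4R$, then $T\leq\ell+5$. So in every case $\ell\geq 4R-14$.
\end{proof}

\section{Bounds for the size of $M_R$. (Proof of Theorem \ref{example} B and C.)}

In this section lengths and distances are measured in $M_R$, but the functions $z$ and $s$ keep their meaning from Section 2. Note that $g\leq h$ on $\Omega_\delta$.

By Lemma \ref{ribs}, $Y_\delta=Y\cap\Omega_\delta$ is a compact tripod. Each rib starting on $Y_\delta$ meets $\Omega_\delta$ in an initial segment, and the other ribs miss $\Omega_\delta$. Continue such a segment from its endpoint on $\partial\Omega_\delta$ to $p$ along a radius of the cap. We call the resulting path an {\it extended rib}. By Lemma \ref{ribs}, $s\leq R-z/3+5/3$ on $\Omega_\delta$. Therefore the part of an extended rib between a point $x\in\Omega_\delta$ and $p$ has length at most
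\begin{equation}\label{top}
R+2-{z(x)\over 3}-s(x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{example} B]
All points of the cap are within $1/3$ of $p$. So (\ref{top}) shows that $\rad(M_R)\leq R+2$, and that any point of the cap is within $R+3$ of any point of $M_R$.

Let $x,x'\in\Omega_\delta$ and $\sigma=z(x)+s(x)+z(x')+s(x')$. The routes through $o$ and through $p$ give
$$\dist(x,x')\leq\sigma,\qquad\dist(x,x')\leq 2R+4-{\sigma\over 3}.$$
Adding these inequalities with the weights $1/4$ and $3/4$ we obtain $\dist(x,x')\leq{3\over 2}R+3$.

To bound the width, extend the map $\Pi:\Omega_\delta\to Y_\delta$ continuously over the cap. This is possible because $Y_\delta$ is contractible. Two points of $\Omega_\delta$ in the same fiber lie on a closed curve formed by two extended ribs. The length of this curve is at most $2(R+2)$, so the two points are within $R+2$ of each other. Hence all fibers have diameter at most $R+3$.
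\end{proof}

For the filling radius we will use its well-known relation to Vietoris--Rips complexes (see \cite{LMO}). We include the short argument for the direction that we need.

\begin{proof}[Proof of Theorem \ref{example} C]
Put $a={2\over 3}(R+2)$ and fix a small $\epsilon>0$. We first fill $M_R$ by tetrahedra whose vertex sets have diameter at most $a+\epsilon$.

Parametrize each extended rib by $[0,3/2]$ with constant speed. This speed is at most $a$. Let $e_0,e_1,e_2$ be the three extended ribs from $o$ to $p$, indexed modulo $3$. Let $\gamma_j$ be the loop that follows $e_j$ and returns along $e_{j+1}$. It is an $a$-Lipschitz map of the circle $C=\mathbb R/3\mathbb Z$. Move the common initial point of the two ribs from $o$ to the end of the leg of $Y_\delta$ that lies between them. At the end the loop becomes a radius of the cap traversed twice, and we contract it to $p$ along itself. This gives a homotopy $H_j:C\times[0,1]\to M_R$ from $\gamma_j$ to $p$ through $a$-Lipschitz loops. Together the three homotopies form a $2$-cycle that covers a generic point of $\Omega_\delta$ once. So this cycle represents the fundamental class.

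Subdivide $C$ into an even number of equal arcs, so that $0$, $1$, $3/2$ and $2$ are among the vertices, and regard $C$ as the boundary of a convex polygon $\Delta$. Triangulate $\Delta$ without new vertices as follows. Take the triangles $[0,1,2]$ and $[1,{3\over 2},2]$. Then triangulate the four remaining polygons, which lie over the arcs $[0,1]$, $[1,{3\over 2}]$, $[{3\over 2},2]$ and $[2,3]$, symmetrically with respect to $t\mapsto-t$. Any two vertices of a triangle are at distance at most $1$ in $C$.

Choose the subdivision of $C$ and a subdivision of $[0,1]$ so fine that each $H_j$ maps every cell of $C\times[0,1]$ to a set of diameter at most $\epsilon$. Triangulate the prisms of $\Delta\times[0,1]$ without new vertices. All vertices lie in $C\times[0,1]$, and $H_j$ maps the vertex set of each simplex to a set of diameter at most $a+\epsilon$. Thus we get simplicial maps from $\Delta\times[0,1]$ to the complex $\mathcal V$ whose simplices are the finite subsets of $M_R$ of diameter at most $a+\epsilon$. They send $\Delta\times\{1\}$ to $p$.

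Let $\Sigma$ be the sum of the three images of $C\times[0,1]$ in $\mathcal V$. It is homologous in $\mathcal V$ to the sum of the three images of $\Delta\times\{0\}$. In the latter sum the polygons over the four arcs cancel in pairs, because each $e_j$ is traversed once in each direction. With $y_j=e_j(1)$, what remains is
$$\sum_j\big([o,y_j,y_{j+1}]+[y_j,p,y_{j+1}]\big)=\partial[p,y_0,y_1,y_2]-\partial[o,y_0,y_1,y_2].$$
We have $\dist(o,y_j)\leq a$ and $\dist(p,y_j)\leq a/2$, and hence $\dist(y_i,y_j)\leq a$. So both tetrahedra belong to $\mathcal V$, and $\Sigma$ bounds in $\mathcal V$.

Now map $\mathcal V$ to $L^\infty(M_R)$. Send the barycenter of a simplex $\sigma$ to the function
$$c_\sigma={1\over 2}\diam\sigma+\min_{x\in\sigma}\dist(x,\cdot),$$
and extend affinely over the barycentric subdivision. For each vertex $x$ of $\sigma$ we have $\|c_\sigma-\dist(x,\cdot)\|_\infty\leq{1\over 2}\diam\sigma$. Since balls are convex, the image of $\mathcal V$ lies in the closed ${1\over 2}(a+\epsilon)$-neighborhood of $M_R$. The simplices of $\Sigma$ have diameter at most $\epsilon$, so the image of $\Sigma$ is pointwise within $2\epsilon$ of the cycle formed by the maps $H_j$. The linear homotopy between these two cycles stays in the same neighborhood. Hence the fundamental class vanishes there. Letting $\epsilon\to 0$ we obtain $\FillRad(M_R)\leq a/2$.
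\end{proof}

This completes the proofs of Theorem \ref{example} and of Main Theorem A.

\section{Upper bounds for $L(M)$. (Proof of Main Theorem B.)}

By Theorem \ref{example} the three suprema in Theorem B are at least $12$, $4$ and $4$. The first one is at most $12$ by Sabourau's theorem (\ref{sab}). It remains to prove that $L(M)\leq 4\rad(M)$ and $L(M)\leq 4\wid(M)$.

We need the following form of the Almgren--Pitts min-max principle for surfaces. It is due to J.~Pitts \cite{P} and to E.~Calabi and J.~Cao \cite{CC}; see also \cite{NR} and \cite{S}.

\begin{theorem}\label{minmax}
Let $(c_t)_{t\in[0,1]}$ be a continuous family of $1$-cycles on a Riemannian $2$-sphere $M$, each consisting of at most two piecewise smooth closed curves, with $c_0=c_1=0$. Suppose that the $2$-cycle swept out by this family is non-zero in $H_2(M;\mathbb Z)$. Then $L(M)\leq\sup_t\operatorname{length}(c_t)$.
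\end{theorem}

The next proposition restates the argument of \cite{NR} and \cite{S} in a form that suits our purposes.

\begin{proposition}\label{tetra}
Let $\mathcal T$ be a sufficiently fine triangulation of a Riemannian $2$-sphere $M$. Let $\mathcal K\supset\mathcal T$ be a finite simplicial complex in which the fundamental class of $M$ vanishes. Suppose that the vertices of $\mathcal K$ are mapped to $M$, with the vertices of $\mathcal T$ fixed, so that for each $2$-simplex the sum of the three distances between the images of its vertices is at most $P$. Then $L(M)\leq 2P$.
\end{proposition}

\begin{proof}
Suppose that $L(M)>2P$. Map the edges of $\mathcal K$ to minimizing geodesics. The Birkhoff curve shortening process contracts the boundary of each $2$-simplex to a point through curves of length at most $P$. Use these contractions to extend the map to the $2$-skeleton. The triangles of $\mathcal T$ are contracted inside small convex balls, so the restriction of the map to $\mathcal T$ is homotopic to the identity. As the fundamental class bounds in $\mathcal K$, the map has non-zero degree on the boundary of some $3$-simplex $[x_0,x_1,x_2,x_3]$.

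We sweep out this boundary as follows. Run backwards the contractions of the two faces that contain the edge $x_0x_1$. The resulting $1$-cycle is the sum of the quadrilateral $x_0x_2x_1x_3$ and the edge $x_0x_1$ traversed in both directions. Shrink this doubled edge to a point, and then create the doubled edge $x_2x_3$ from a point. Now the cycle is the sum of the boundaries of the two other faces, and we contract them. All these cycles have length at most $2P$, which contradicts Theorem \ref{minmax}.
\end{proof}

\begin{proof}[Proof of Main Theorem B]
Fix a small $\epsilon>0$. All triangulations of $M$ below have simplices of diameter at most $\epsilon$.

{\it The radius.} Let $\mathcal K$ be the cone over $\mathcal T$. Map its apex to a point that is within $\rad(M)$ of all points of $M$. Proposition \ref{tetra} applies with $P=2\rad(M)+3\epsilon$.

{\it The width.} Let $u>\wid(M)$, and take a map from $M$ to a finite graph $\Gamma$ with all fibers of diameter $<u$. By compactness, the preimages of all sufficiently small subsets of $\Gamma$ also have diameter $<u$. Subdivide $\Gamma$ finely and pass to a simplicial approximation. We obtain a simplicial map $f:\mathcal T\to\Gamma$ for which the preimage of each closed simplex has diameter $<u$.

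Call the connected components of the preimages of the vertices of $\Gamma$ {\it pieces}. They are subcomplexes of $\mathcal T$, and each vertex of $\mathcal T$ lies in exactly one of them. Let $\Gamma'$ be the graph whose vertices are the pieces, two of them being adjacent if an edge of $\mathcal T$ joins them. Every triangle of $\mathcal T$ has an edge that is collapsed by $f$, so it meets at most two pieces. Hence sending each vertex to its piece defines a simplicial map $f':\mathcal T\to\Gamma'$. Each piece, and each union of two adjacent pieces, has diameter $<u$.

Let $\mathcal K_0$ be the union of the joins $\sigma*f'(\sigma)$ over all simplices $\sigma$ of $\mathcal T$. The inclusion $\mathcal T\subset\mathcal K_0$ is homotopic to $f'$, which takes values in a graph. So the fundamental class vanishes in $\mathcal K_0$.

Choose a vertex $x_A$ of $\mathcal T$ in each piece $A$, and map the vertex $A$ of $\Gamma'$ to $x_A$. If $A$ and $B$ are adjacent, then $x_A$ and $x_B$ can be joined by an edge path in $\mathcal T$ with all vertices in $A\cup B$. Subdivide the edge $AB$ of $\Gamma'$ into as many parts as this path has edges, and map the new vertices to the successive vertices of the path. Let $\mathcal K$ be the induced subdivision of $\mathcal K_0$.

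Each $2$-simplex of $\mathcal K$ has either two vertices in $\mathcal T$ or two vertices in the subdivided graph $\Gamma'$. The images of these two vertices are within $\epsilon$ of each other. The images of all three vertices lie in one piece or in two adjacent pieces. So Proposition \ref{tetra} applies with $P=2u+\epsilon$.

Letting $\epsilon\to 0$ and $u\to\wid(M)$ we conclude that $L(M)\leq 4\rad(M)$ and $L(M)\leq 4\wid(M)$.
\end{proof}

\end{document}
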